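\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ke}{\mathcal{K}_e^n}
\newcommand{\Ent}{\mathsf{S}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[The Gaussian cone measure and the KKL inequality]{The Gaussian cone measure and the KKL inequality for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Math Subject Classifications}: 52A40, 52A21, 60E15}

\begin{abstract}
The Kahn-Kalai-Linial inequality for the total Gaussian cone measure of an origin-symmetric convex body is proved with the optimal logarithmic factor. As a consequence, Tikhomirov's concentration estimate and randomized Dvoretzky theorem in the $\ell$-position are extended from unconditional norms to all norms. A dimension-free junta theorem for symmetric convex bodies is also obtained.
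\end{abstract}

\maketitle

\section{Introduction}

The theorem of Kahn-Kalai-Linial \cite{KKL} says that if every coordinate has small influence on a Boolean function, then the total influence exceeds the variance by a logarithmic factor. Together with Talagrand's inequality \cite{Tal} and Friedgut's junta theorem \cite{Fri}, it underlies much of the theory of sharp thresholds and superconcentration, see \cite{Cha}. Gaussian versions were given by Keller-Mossel-Sen \cite{KMS} and Cordero-Erausquin and Ledoux \cite{CL}. They refer to a fixed orthonormal basis, which a general convex body does not provide.

There is a basis-free formulation in terms of the Gaussian cone measure. Let $\gamma^n$ be the standard Gaussian measure and $\Ke$ the class of origin-symmetric convex bodies in $\R^n$. For $K\in\Ke$, the \emph{Gaussian surface area measure} \cite{HXZ} and the \emph{Gaussian cone measure} of a Borel set $\omega\subset S^{n-1}$ are
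$$
S_{\gamma^n}(K,\omega)=\frac1{(\sqrt{2\pi})^{n}}\int_{\nu_K^{-1}(\omega)}e^{-\frac{|x|^2}2}d\mathcal H^{n-1}(x),\qquad
C_{\gamma^n}(K,\omega)=\int_\omega h_K\,dS_{\gamma^n}(K,\cdot),
$$
where $\nu_K$ is the outer unit normal and $h_K$ is the support function. Put
\begin{equation}\label{defA}
A(K)=\int_K(\Id-x\otimes x)\,d\gamma^n(x).
\end{equation}
Up to a normalizing constant, $\langle A(K)u,u\rangle$ is the \emph{convex influence} of the direction $u\in S^{n-1}$, introduced by De-Nadimpalli-Servedio \cite{DNS}. By the divergence theorem, the total influence $\tr A(K)$ is the total Gaussian cone measure (see \cite[Lemma 67]{DNS2}, where this is credited to Neeman). We write
\begin{gather*}
I(K)=\tr A(K)=C_{\gamma^n}(K,S^{n-1}),\qquad \delta(K)=\max_{u\in S^{n-1}}\langle A(K)u,u\rangle,\\
v(K)=\gamma^n(K)\big(1-\gamma^n(K)\big).
\end{gather*}
The letters $c,C$ denote positive absolute constants, which may change from line to line. It was shown in \cite{DNS} that, for small $\delta(K)/v(K)$,
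\begin{equation}\label{old}
I(K)\ge c\,v(K)\sqrt{\log\frac{v(K)}{\delta(K)}}.
\end{equation}
As pointed out there, this is quadratically weaker than the Boolean inequality. To our knowledge, \eqref{old} has remained the best bound for the following problem.

\begin{problem}\label{pro1}
Does \eqref{old} hold without the square root?
\end{problem}

We show that it does.

\begin{theorem}\label{kkl}
For every $n$ and every $K\in\Ke$,
$$C_{\gamma^n}(K,S^{n-1})\ge 10^{-4}\,v(K)\log\frac{v(K)}{\delta(K)}.$$
\end{theorem}

The cube shows that this is optimal up to the value of the constant.

We take the Gaussian cone measure from the approach of Shan-Hu-Xu \cite{SHX} to Gaussian Minkowski problems for $C$-pseudo-cones. They work with the Gaussian volume of the set itself, obtain the cone measure as its logarithmic variation, prescribe this measure by maximizing the volume against a logarithmic functional, and derive a Minkowski type inequality from log-concavity. Similar steps appear below with linear images in place of Wulff shapes, so that the first variation becomes the matrix \eqref{defA}. Log-concavity then also restricts the Hessian of the Gaussian volume under translations. The main ingredient is an estimate for the von Neumann entropy (Lemma \ref{entropy}). It takes the place of hypercontractivity and needs no basis.

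The maximizers in our setting are the bodies in Bobkov's \emph{maximal Gaussian measure position} \cite{Bob}, that is, those with $\gamma^n(TK)\le\gamma^n(K)$ for all $T\in SL(n)$. See Paouris-Pathak \cite{PP} for recent work on this position.

\begin{theorem}\label{maxpos}
Let $0<p<1$. Every body in $\Ke$ has a linear image of Gaussian volume $p$ in maximal Gaussian measure position. Every $K\in\Ke$ in this position satisfies
$$C_{\gamma^n}(K,S^{n-1})\ge c\,v(K)\log n.$$
If moreover $\gamma^n(K)=\frac12$, then $\gamma^n((1-\varepsilon)K)\le\frac12\exp(-c\,\varepsilon^2\log^2n)$ for $0<\varepsilon<1$.
\end{theorem}

The main application concerns another extremal position. Let $G$ be a standard Gaussian vector in $\R^n$. A norm is in \emph{$\ell$-position} if
\begin{equation}\label{ell}
\E\|G\|^p\le\E\|TG\|^p\quad\text{for all }T\in SL(n).
\end{equation}
The usual choice is $p=2$, and we also allow $p=1$. Every norm can be brought to this position by a linear map.

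Milman's proof \cite{Mil} of Dvoretzky's theorem rests on Gaussian concentration. In John's position, this bounds the probability that $\|G\|$ has a relative deviation $\varepsilon$ by $Cn^{-c\varepsilon^2}$. Tikhomirov \cite{Tik} obtained the much stronger bound $Cn^{-c\varepsilon}$ for norms in $\ell$-position that have a $1$-unconditional basis. Paouris-Valettas \cite{PV} later reached it for every norm, but in a special position constructed through the Alon-Milman theorem. As far as we know, the following question has stayed open.

\begin{problem}\label{pro2}
Does Tikhomirov's theorem hold for all norms in $\ell$-position?
\end{problem}

The answer is again affirmative.

\begin{theorem}\label{ellthm}
Let $\|\cdot\|$ be a norm on $\R^n$, $n\ge2$, in $\ell$-position. Then the following hold:
\begin{enumerate}
\item For every $\varepsilon>0$,
$$\PP\big(\big|\|G\|-\E\|G\|\big|>\varepsilon\,\E\|G\|\big)\le Cn^{-c\max\{\varepsilon,\varepsilon^2\}}.$$
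In particular, $\operatorname{Var}\|G\|\le C(\E\|G\|)^2/\log^2n$.
\item If $0<\varepsilon\le\frac12$ and $1\le k\le c\,\varepsilon\log n/\log(1/\varepsilon)$, then a Haar distributed $k$-dimensional subspace $E$ satisfies
$$\max_{x\in E\cap S^{n-1}}\|x\|\le(1+\varepsilon)\min_{x\in E\cap S^{n-1}}\|x\|$$
with probability at least $1-Cn^{-c\varepsilon}$.
\end{enumerate}
\end{theorem}

Both parts have the optimal order for $\ell_\infty^n$; for the second, see \cite{Tik2}.

Finally, an analogue of Friedgut's theorem was conjectured in \cite{DNS}: a symmetric convex set of total influence at most $I$ should be $\varepsilon$-close to one that depends on $\exp(CI/\varepsilon)$ directions. We do not reach this bound. We prove a dimension-free one whose exponent is larger by the factor $\varepsilon^{-1}\log^2(I/\varepsilon)$.

\begin{theorem}\label{junta}
Let $I\ge1$, $0<\varepsilon\le\frac12$, and let $K\in\Ke$ satisfy $I(K)\le I$. Then there are a subspace $E$ and a symmetric convex set $J=J+E^\perp$, possibly empty, such that
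$$\gamma^n(K\triangle J)\le\varepsilon\quad\text{and}\quad\dim E\le\exp\Big(\frac{CI}{\varepsilon^2}\log^2\frac I\varepsilon\Big).$$
\end{theorem}

\section{Preliminaries}\label{prelim}

For a matrix, $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ denote the nuclear, Hilbert-Schmidt and operator norms. The order on symmetric matrices is written $\preceq$. The one-dimensional Gaussian density and distribution function are $\varphi$ and $\Phi$. For $K\in\Ke$ we put $\Per(K)=S_{\gamma^n}(K,S^{n-1})$.

By Pr\'ekopa's theorem \cite{Pre}, marginals of log-concave functions are log-concave. In particular, $\gamma^n(tK+y)$ is log-concave in $(t,y)$. By Ehrhard's inequality \cite{Ehr}, $t\mapsto\Phi^{-1}(\gamma^n(tK))$ is concave. The Brascamp-Lieb inequality \cite{BL} says that the quadratic form
\begin{equation}\label{BL}
\mathcal Q(\psi)=\int_K|\nabla\psi|^2d\gamma^n-\int_K\psi^2d\gamma^n+\frac1{\gamma^n(K)}\Big(\int_K\psi\,d\gamma^n\Big)^2
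\end{equation}
is nonnegative on smooth functions.

Let $(B_t)$ be a standard Brownian motion in $\R^n$. For Lipschitz $F$ and $X=F(y+B_d)$, the logarithmic Sobolev inequality \cite{Gro} reads
\begin{equation}\label{LSI}
\E[X^2\log X^2]-\E X^2\log\E X^2\le2d\,\E|\nabla F(y+B_d)|^2.
\end{equation}
For bounded measurable $F$, Parseval's identity for the Hermite expansion reads
\begin{equation}\label{parseval}
\E F(y+B_d)^2=\sum_{k\ge0}\frac{d^k}{k!}\big\|\nabla_y^k\,\E F(y+B_d)\big\|_2^2 .
\end{equation}

Given $K\in\Ke$, expand $1_K=\sum_\alpha a_\alpha H_\alpha$ in the orthonormal Hermite basis of $L^2(\gamma^n)$. By symmetry, $a_\alpha=0$ for odd $|\alpha|$. For $0\le t<1$ define
$$g_t(y)=\PP(y+B_{1-t}\in K),\qquad M_t=\nabla^2g_t(B_t),\qquad W(t)=\E g_t(B_t)^2 .$$
The function $g_t$ is positive, even and log-concave, and its derivatives of every order are bounded. Each derivative, evaluated at $B_t$, is a martingale. Moreover,
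\begin{equation}\label{hermite}
g_t(y)=\sum_\alpha a_\alpha t^{|\alpha|/2}H_\alpha(y/\sqrt t)\quad(t>0),\qquad W(t)=\sum_\alpha a_\alpha^2t^{|\alpha|}.
\end{equation}
Thus $W$ extends to $t=1$, and $W(1)-W(0)=v(K)$. All derivatives of $W$ are nonnegative, so Taylor's formula gives
\begin{equation}\label{Wder}
W'(t)\le\frac{v(K)}{1-t},\qquad \E\|M_t\|_2^2=W''(t)\le\frac{2v(K)}{(1-t)^2}.
\end{equation}
The difference $W(1)-W(t)$ equals $\PP(G\in K,\,G'\notin K)$ for standard Gaussian vectors $G,G'$ with correlation $t$. Ledoux's inequality \cite{Led} states that
\begin{equation}\label{ledoux}
W(1)-W(t)\le\frac{\arccos t}{\sqrt{2\pi}}\Per(K)\le\sqrt{1-t}\,\Per(K),\qquad0\le t\le1.
\end{equation}

For a positive semidefinite $n\times n$ matrix $\rho$, we use the homogeneous form of the \emph{von Neumann entropy},
$$\Ent(\rho)=(\tr\rho)\log(\tr\rho)-\tr(\rho\log\rho).$$
It vanishes on matrices of rank at most one, and
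\begin{equation}\label{Sbounds}
0\le(\tr\rho)\log\frac{\tr\rho}{\|\rho\|_\infty}\le\Ent(\rho)\le(\tr\rho)\log n .
\end{equation}
The function $\Ent$ is concave and positively homogeneous of degree one. Being nonnegative, it is therefore monotone with respect to $\preceq$. The upper bound for the entropy of a mixture gives
\begin{equation}\label{mixture}
\Ent(\rho_0+\rho_1+\rho_2)\le\Ent(\rho_0)+\Ent(\rho_1)+\Ent(\rho_2)+(\log3)\tr(\rho_0+\rho_1+\rho_2).
\end{equation}
For these facts see \cite[Section 11.3]{NC}. The second derivative of $\tr(\rho\log\rho)$ at a positive definite $\rho$ in a symmetric direction $X$ is
$$\mathcal I(\rho,X)=\int_0^\infty\tr\big(X(\rho+\lambda\Id)^{-1}X(\rho+\lambda\Id)^{-1}\big)d\lambda .$$
The following result of Lieb \cite{Lie} will be needed.

\begin{lemma}\label{lieb}
The function $\mathcal I$ is jointly convex in $(\rho,X)$.
\end{lemma}

\section{Gaussian cone measure and influences}

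Throughout this section, $K\in\Ke$. We begin with the variational formula and the Minkowski type inequality. They correspond to the ones used for pseudo-cones in \cite{SHX}.

\begin{lemma}\label{variation}
For every $n\times n$ matrix $X$,
$$\frac d{dt}\Big|_{t=0}\gamma^n(e^{tX}K)=\tr(XA(K)).$$
In particular, $t\frac d{dt}\gamma^n(tK)=I(tK)$ for $t>0$, and
\begin{equation}\label{minkowski}
\log\gamma^n(tK)-\log\gamma^n(K)\le(t-1)\frac{I(K)}{\gamma^n(K)}.
\end{equation}
\end{lemma}

\begin{proof}
For the first formula, differentiate
$$\gamma^n(e^{tX}K)=(2\pi)^{-n/2}\int_Ke^{t\tr X-|e^{tX}x|^2/2}dx.$$
Inequality \eqref{minkowski} says that the concave function $\log\gamma^n(tK)$ lies below its tangent at $t=1$.
\end{proof}

Small influences force a large inradius. This observation is the basis of the proof of \eqref{old} in \cite{DNS}, and we need it in the following form.

\begin{lemma}\label{inradius}
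We have $0\prec A(K)\preceq\gamma^n(K)\Id$ and
$$I(K)\ge\Per(K)\sqrt{2\log\frac{\gamma^n(K)}{\delta(K)}}.$$
\end{lemma}

\begin{proof}
The upper bound for $A(K)$ is clear. Fix $u\in S^{n-1}$. The function $m(s)=\gamma^{n-1}\{y\in u^\perp:y+su\in K\}$ is even and log-concave. Hence it is a positive mixture of indicators of intervals $[-a,a]$ with $a\le h_K(u)$. For each such interval,
$$\int_{-a}^a(1-s^2)\varphi(s)ds=2a\varphi(a)\ge e^{-a^2/2}\int_{-a}^a\varphi(s)ds .$$
Therefore $\langle A(K)u,u\rangle\ge e^{-h_K(u)^2/2}\gamma^n(K)>0$. This gives $h_K(u)^2\ge2\log(\gamma^n(K)/\delta(K))$. Now integrate $h_K$ with respect to $S_{\gamma^n}(K,\cdot)$.
\end{proof}

A direction of small influence almost gives equality in the Brascamp-Lieb inequality. We exploit this through the associated bilinear form, as Courtade-Fathi \cite{CF} did in their stability estimate.

\begin{lemma}\label{covariance}
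For $0<t<1$,
$$\E\big[\nabla g_t(B_t)\otimes\nabla g_t(B_t)\big]\preceq\frac{A(K)}{1-t}.$$
\end{lemma}

\begin{proof}
After a rotation, it suffices to test the inequality on $e_1$. By \eqref{hermite} and $\partial_1H_\alpha=\sqrt{\alpha_1}H_{\alpha-e_1}$,
$$b:=\E(\partial_1g_t(B_t))^2=\sum_\alpha\alpha_1t^{|\alpha|-1}a_\alpha^2 .$$
Consider the smooth function $\psi=\sum_\alpha a_\alpha t^{|\alpha|-1}\partial_1H_\alpha$. We have $(x_1-\partial_1)\partial_1H_\alpha=\alpha_1H_\alpha$ and $\int_Kx_1d\gamma^n=0$. So the form \eqref{BL} and its polarization satisfy
$$\mathcal Q(x_1)=\langle A(K)e_1,e_1\rangle,\qquad\mathcal Q(x_1,\psi)=\int_K(\partial_1\psi-x_1\psi)d\gamma^n=-b .$$
Since $jt^j\le1/(1-t)$ for all integers $j\ge0$,
$$\mathcal Q(\psi)\le\int_{\R^n}|\nabla\psi|^2d\gamma^n=\sum_\alpha\alpha_1(|\alpha|-1)t^{2(|\alpha|-1)}a_\alpha^2\le\frac b{1-t}.$$
The Cauchy-Schwarz inequality for the nonnegative form $\mathcal Q$ gives $b^2\le\langle A(K)e_1,e_1\rangle\,b/(1-t)$, as required.
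\end{proof}

The last lemma of this section shows that the total cone measure controls the nuclear norm of the Hessian.

\begin{lemma}\label{nuclear}
For $0<t<1$,
$$\E\big[\|M_t\|_2\|M_t\|_1\big]\le\frac{8v(K)}{(1-t)^2}+\frac{\sqrt2\,I(K)}{1-t}.$$
\end{lemma}

\begin{proof}
By log-concavity, the matrix $\nabla^2g_t=g_t^{-1}\nabla g_t\otimes\nabla g_t+g_t\nabla^2\log g_t$ has at most one positive eigenvalue. Consequently,
\begin{equation}\label{oneplus}
\|M_t\|_1\le2\|M_t\|_2-\tr M_t .
\end{equation}
Write $-\tr M_t=Z_1+Z_2$, where
$$Z_1=t^{-1}\langle B_t,\nabla g_t(B_t)\rangle-\Delta g_t(B_t),\qquad Z_2=-t^{-1}\langle B_t,\nabla g_t(B_t)\rangle .$$
By \eqref{hermite}, $Z_1=\sum_\alpha|\alpha|a_\alpha t^{|\alpha|/2-1}H_\alpha(B_t/\sqrt t)$. Only terms with $|\alpha|\ge2$ occur, so $\E Z_1=0$ and $\E Z_1^2\le2W''(t)$. As $g_t$ is even and log-concave, $Z_2\ge0$. The martingale property gives
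$$\E Z_2=-\E\tr M_t=-\Delta g_0(0)=I(K).$$
Finally, \eqref{parseval} with $F=1_K$ and $d=1-t$ shows that $\|M_t\|_2\le\sqrt2/(1-t)$ pointwise. Multiply \eqref{oneplus} by $\|M_t\|_2$. Use this pointwise bound for the term with $Z_2$, and the Cauchy-Schwarz inequality for the term with $Z_1$. We get
$$\E\big[\|M_t\|_2\|M_t\|_1\big]\le(2+\sqrt2)W''(t)+\frac{\sqrt2\,I(K)}{1-t},$$
and \eqref{Wder} finishes the proof.
\end{proof}

\section{Entropy of the gradient}

Fix $K\in\Ke$ and an orthogonal projection $\Pi$ of $\R^n$. Only the case $\Pi=\Id$ is needed before Section \ref{secjunta}. For $0\le t<1$ put
$$V_t=\Pi\nabla g_t(B_t),\qquad\Gamma_t=\E[V_t\otimes V_t],\qquad q(t)=\tr\Gamma_t .$$
By \eqref{hermite}, $q$ is a power series with nonnegative coefficients, $q\le W'$, and $q'(t)=\E\|\Pi M_t\|_2^2$.

If the influences are small, Lemma \ref{covariance} and \eqref{Sbounds} bound $\Ent(\Gamma_t)$ from below. The aim of this section is an upper bound. For $0\le r\le s<1$ define
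$$\rho_{r,s}=\E[V_s\otimes V_s\mid B_r],\qquad\sigma(r,s)=\E\,\Ent(\rho_{r,s}).$$
Thus $\sigma(0,s)=\Ent(\Gamma_s)$ and $\sigma(s,s)=0$.

We first compare a long time interval with a short one. The convexity used here is a continuous form of the known subadditivity of matrix entropy, see Chen-Tropp \cite{CT}.

\begin{lemma}\label{longshort}
For $0\le r\le r'<s<1$,
$$\frac{\sigma(r,s)}{s-r}\le\frac{\sigma(r',s)}{s-r'}+2q'(s).$$
\end{lemma}

\begin{proof}
We claim that $\Theta(r)=\E\tr(\rho_{r,s}\log\rho_{r,s})$ is convex on $[0,s]$. For $\epsilon>0$ write $\rho_{r,s}+\epsilon\Id=U(r,B_r)$. Then $U\succeq\epsilon\Id$ solves the backward heat equation and is bounded together with its derivatives. By It\^o's formula,
$$\frac d{dr}\E\tr(U\log U)(r,B_r)=\frac12\sum_{i=1}^n\E\,\mathcal I\big(U(r,B_r),\partial_iU(r,B_r)\big).$$
Each pair $(U,\partial_iU)(r,B_r)$ is a martingale. By Lemma \ref{lieb} and Jensen's inequality, the right-hand side is nondecreasing in $r$. Letting $\epsilon\to0$ proves the claim.

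Put $T_r=\tr\rho_{r,s}=\E[|V_s|^2\mid B_r]$. Since $\rho_{s,s}$ has rank at most one, the definition of $\Ent$ gives
$$\Theta(s)-\Theta(r)=\sigma(r,s)+\E[T_s\log T_s-T_r\log T_r].$$
The last expectation is nonnegative by Jensen's inequality. It is at most $2(s-r)q'(s)$, by \eqref{LSI} applied to $F=|\Pi\nabla g_s|$ conditionally on $B_r$. It remains to note that $(\Theta(s)-\Theta(r))/(s-r)$ is nondecreasing in $r$.
\end{proof}

Next we compare a short interval with a longer one. The point is that the longer interval enters with a quadratically small coefficient.

\begin{lemma}\label{shortlong}
Let $r,d>0$ with $r+8d<1$, and let $\theta\ge1$. Then
\begin{align*}
\sigma(r,r+d)\le{}&\frac{\sigma(r,r+8d)}{64}+q(r+d)\log3\\
&+2d\Big(q'(r)\log\theta+\frac{\E[\|M_r\|_2\|M_r\|_1]}\theta\Big).
\end{align*}
\end{lemma}

\begin{proof}
Apply \eqref{parseval} at $y=B_r$ to $F=\langle\Pi\nabla g_{r+z},w\rangle$, where $w\in\R^n$. We obtain
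$$\rho_{r,r+z}=\sum_{k\ge0}z^kP_k\qquad(0<z<1-r).$$
The matrices $P_k$ are positive semidefinite and do not depend on $z$, since
$$\langle P_kw,w\rangle=\frac1{k!}\big\|\nabla^k\langle\Pi\nabla g_r,w\rangle(B_r)\big\|_2^2 .$$
In particular, $P_0=V_r\otimes V_r$ and $P_1=\Pi M_r^2\Pi$. Comparing coefficients gives
$$\sum_{k\ge2}d^kP_k\preceq\frac1{64}\rho_{r,r+8d}.$$
By \eqref{mixture}, the monotonicity and homogeneity of $\Ent$, and $\Ent(P_0)=0$,
\begin{equation}\label{split}
\Ent(\rho_{r,r+d})\le d\,\Ent(P_1)+\frac1{64}\Ent(\rho_{r,r+8d})+(\log3)\tr\rho_{r,r+d}.
\end{equation}
Let $\lambda_i$ be the nonzero singular values of $\Pi M_r$, and let $\lambda=\|\Pi M_r\|_2$. Since $\log x\le\log\theta+x/\theta$ for $x>0$,
$$\Ent(P_1)=2\sum_i\lambda_i^2\log\frac\lambda{\lambda_i}\le2\lambda^2\log\theta+\frac{2\lambda}\theta\sum_i\lambda_i\le2\lambda^2\log\theta+\frac2\theta\|M_r\|_2\|M_r\|_1 .$$
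Insert this into \eqref{split} and take expectations.
\end{proof}

Alternating the two comparisons gives the main estimate.

\begin{lemma}\label{entropy}
Let $0<d<s$ with $s+16d<1$, and let $\theta\ge1$. Put
$$Q=q(s+16d),\qquad D=\sup_{0<t\le s+16d}\E\big[\|M_t\|_2\|M_t\|_1\big].$$
Then
$$\Ent(\Gamma_s)\le4\Big(\frac Qd\log(e\theta)+\frac D\theta\Big).$$
\end{lemma}

\begin{proof}
Set $s_0=s$, and for $j\ge0$ define
$$d_j=2^{-j}d,\qquad r_j=s_j-d_j,\qquad s_{j+1}=r_j+8d_j,\qquad X_j=\frac{\sigma(r_j,s_j)}{d_j}.$$
Since $s_{j+1}=s_j+7d_j$, all $r_j$ and $s_j$ lie in $[s-d,s+14d]$. On this interval $q\le Q$, and the convexity of $q$ gives $2q'\le Q/d$. Lemma \ref{longshort} yields
\begin{equation}\label{twouses}
\Ent(\Gamma_s)\le X_0+\frac Qd,\qquad\frac{\sigma(r_j,s_{j+1})}{8d_j}\le X_{j+1}+\frac Qd .
\end{equation}
Apply Lemma \ref{shortlong} to $r_j$ and $d_j$, divide by $d_j$, and use the second inequality in \eqref{twouses}. With $Y=\frac{2Q}d\log(e\theta)+\frac{2D}\theta$, we find
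$$X_j\le\frac18\Big(X_{j+1}+\frac Qd\Big)+2^j\frac Qd\log3+\frac Qd\log\theta+\frac{2D}\theta\le\frac{X_{j+1}}8+2^jY.$$
By \eqref{Sbounds}, $X_j\le2^j(Q/d)\log n$, so $8^{-j}X_j\to0$. Hence $X_0\le\sum_{j\ge0}4^{-j}Y=\frac43Y$. The first inequality in \eqref{twouses} now gives $\Ent(\Gamma_s)\le2Y$.
\end{proof}

\section{KKL inequality for convex bodies}

The entropy estimate shows that $W$ grows little away from $t=1$, and the perimeter bound shows that it grows little near $t=1$. We now combine the two.

\begin{proof}[Proof of Theorem \ref{kkl}]
Write $I,v,\delta$ for $I(K),v(K),\delta(K)$. We may assume that $L=\log(v/\delta)$ is positive. Put
$$\kappa=\frac I{vL},\qquad\tau_0=\frac vI=\frac1{\kappa L}.$$
We must show that $\kappa\ge10^{-4}$. Since $W$ is convex,
\begin{equation}\label{half}
W(1)-W(1/2)\ge v/2 .
\end{equation}
Since $v\le\gamma^n(K)$, Lemma \ref{inradius} gives $\Per(K)\le I/\sqrt{2L}$. By \eqref{ledoux},
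\begin{equation}\label{high}
W(1)-W(1-\tau)\le\sqrt{\tau_0}\,\Per(K)\le\sqrt\kappa\,v\qquad\text{for }0\le\tau\le\min\{\tau_0,1\}.
\end{equation}
If $\tau_0\ge\frac12$, then \eqref{half} and \eqref{high} give $\kappa\ge\frac14$. So assume that $\tau_0<\frac12$.

Let $\tau_0\le\tau\le\frac12$ and $N(\tau)=\tau W'(1-\tau)$. We use Lemma \ref{entropy} with
$$\Pi=\Id,\qquad s=1-\tau,\qquad d=\frac\tau{32},\qquad\theta=1+\frac\tau{\tau_0}.$$
Here $q=W'$ and $s+16d=1-\tau/2$. By \eqref{Wder} and Lemma \ref{nuclear},
$$\frac Qd\le\frac{64v}{\tau^2},\qquad D\le\frac{32v}{\tau^2}+\frac{3I}\tau\le\frac{32v\,\theta}{\tau^2}.$$
As $1\le\log(e\theta)\le2+\log(\tau/\tau_0)$, it follows that
$$\Ent(\Gamma_{1-\tau})\le\frac{400v}{\tau^2}\Big(2+\log\frac\tau{\tau_0}\Big).$$
On the other hand, $\tr\Gamma_{1-\tau}=N(\tau)/\tau$, and $\|\Gamma_{1-\tau}\|_\infty\le\delta/\tau$ by Lemma \ref{covariance}. So \eqref{Sbounds} gives
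$$N(\tau)\log\frac{N(\tau)}\delta\le\frac{400v}\tau\Big(2+\log\frac\tau{\tau_0}\Big).$$
If $N(\tau)\ge ve^{-L/2}$, the logarithm on the left is at least $L/2$. Therefore, in every case,
$$N(\tau)\le ve^{-L/2}+\frac{800v}{L\tau}\Big(2+\log\frac\tau{\tau_0}\Big).$$
We integrate with respect to $d\tau/\tau$, using $\int_{\tau_0}^\infty(2+\log(\tau/\tau_0))\tau^{-2}d\tau=3/\tau_0$. This yields
\begin{equation}\label{low}
W(1-\tau_0)-W(1/2)\le ve^{-L/2}\log(\kappa L)+2400\,\kappa v\le2401\,\kappa v,
\end{equation}
because $\log(\kappa L)\le\kappa L$ and $Le^{-L/2}\le1$. Together, \eqref{half}, \eqref{high} and \eqref{low} give $\frac12\le\sqrt\kappa+2401\kappa$. Hence $\kappa\ge10^{-4}$.
\end{proof}

\begin{remark}\label{cube}
Let $K=[-a,a]^n$ with $\gamma^n(K)=\frac12$. As $n\to\infty$, we have $a^2\sim2\log n$ and
$$I(K)=\frac{na\varphi(a)}{2\Phi(a)-1}\sim(\log2)\log n,\qquad\delta(K)=\frac{I(K)}n.$$
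So the logarithm in Theorem \ref{kkl} cannot be improved. By considering $K\cap\{|x|\le r\}$ with $r\to\infty$, one extends the theorem to unbounded symmetric convex sets with $0<\gamma^n(K)<1$, the left-hand side being read as $\tr A(K)$.
\end{remark}

\section{Concentration in extremal positions}

We first treat the maximizers of the Gaussian volume.

\begin{proof}[Proof of Theorem \ref{maxpos}]
Given $K_0\in\Ke$, we minimize $\det T$ over all matrices with $\det T>0$ and $\gamma^n(TK_0)\ge p$. The constraint bounds the width of $TK_0$ from below in every direction, and hence bounds the smallest singular value of $T$ from below. Along a minimizing sequence the determinant is bounded, so the largest singular value is bounded too. Thus a minimizer $T$ exists. If $\gamma^n(T'TK_0)>p$ for some $T'\in SL(n)$, then a slightly smaller multiple of $T'T$ would contradict minimality. Hence $TK_0$ has Gaussian volume $p$ and is in the required position.

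Let $K$ be any body in this position. By Lemma \ref{variation}, $\tr(XA(K))=0$ whenever $\tr X=0$. Therefore
\begin{equation}\label{isotropic}
A(K)=\frac{I(K)}n\,\Id .
\end{equation}
With $x=I(K)/v(K)$, Theorem \ref{kkl} gives $\log n\le10^4x+\log x\le(10^4+1)x$. This is the first inequality.

If $\gamma^n(K)=\frac12$, the concave function $\Phi^{-1}(\gamma^n(tK))$ vanishes at $t=1$ and has derivative $\sqrt{2\pi}\,I(K)$ there. Thus
$$\gamma^n((1-\varepsilon)K)\le\Phi\big(-\sqrt{2\pi}\,\varepsilon I(K)\big)\le\tfrac12e^{-\pi\varepsilon^2I(K)^2},$$
and the second inequality follows.
\end{proof}

In the $\ell$-position, \eqref{isotropic} holds only after averaging over the dilates of $K$. The Minkowski type inequality lets us pass from the average to a single dilate.

\begin{lemma}\label{single}
Let $K\in\Ke$ and $t>0$. Then
$$\delta(tK)^3\le\frac{32\,I(tK)}t\,\Big\|\int_t^\infty A(rK)\,dr\Big\|_\infty .$$
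\end{lemma}

\begin{proof}
Write $\delta,I,p$ for $\delta(tK),I(tK),\gamma^n(tK)$, and put $\eta=\delta^2/(16I)$. Since $\delta\le p\le1$, we have $\eta I/p\le1$. By \eqref{minkowski}, for $t\le r\le(1+\eta)t$,
$$\gamma^n(rK\setminus tK)\le p\,(e^{\eta I/p}-1)\le2\eta I=\delta^2/8 .$$
Choose $u\in S^{n-1}$ with $\langle A(tK)u,u\rangle=\delta$. As $\E(1-\langle G,u\rangle^2)^2=2$, the Cauchy-Schwarz inequality gives $\langle A(rK)u,u\rangle\ge\delta/2$ for these $r$. All the matrices $A(rK)$ are positive definite. So the norm of the integral is at least $t\eta\delta/2=t\delta^3/(32I)$.
\end{proof}

The next theorem holds in any position, with an effective rank in place of the dimension.

\begin{theorem}\label{effective}
Let $\|\cdot\|$ be a norm on $\R^n$, let $p\in\{1,2\}$, and put
$$H=\E\big[\|G\|^p(G\otimes G-\Id)\big],\qquad R=\frac{\tr H}{\|H\|_\infty}.$$
If $R\ge2$, then for every $\varepsilon>0$,
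$$\PP\big(\big|\|G\|-\E\|G\|\big|>\varepsilon\,\E\|G\|\big)\le CR^{-c\max\{\varepsilon,\varepsilon^2\}}.$$
\end{theorem}

\begin{proof}
Scale the norm so that its unit ball $K$ has $\gamma^n(K)=\frac12$. Let $F(t)=\gamma^n(tK)$ and $b=\max_{S^{n-1}}\|\cdot\|$. There is a unit vector $u$ such that
\begin{equation}\label{lip}
\|x\|\ge b\,|\langle x,u\rangle|\quad\text{for all }x\in\R^n.
\end{equation}
Hence $2\Phi(1/b)-1\ge\frac12$, which gives $b\le\frac32$. Gaussian concentration about the median states that
\begin{equation}\label{conc}
\PP\big(\big|\|G\|-1\big|>\varepsilon\big)\le e^{-\varepsilon^2/(2b^2)}.
\end{equation}
In particular, $\E\|G\|^p\le C$. We first prove that
\begin{equation}\label{median}
\PP\big(\big|\|G\|-1\big|>\varepsilon\big)\le CR^{-c\max\{\varepsilon,\varepsilon^2\}}.
\end{equation}
For bounded $R$ this follows from \eqref{conc}, so let $R$ exceed a large absolute constant.

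Since $\|x\|^p=\int_0^\infty pt^{p-1}1_{\{x\notin tK\}}dt$, Fubini's theorem and Lemma \ref{variation} give
$$H=\int_0^\infty pt^{p-1}A(tK)\,dt,\qquad\tr H=p\,\E\|G\|^p\le C .$$
For $t\ge\frac12$ we have $pt^{p-1}\ge1$, so Lemma \ref{single} yields $\delta(tK)^3\le CI(tK)/R$. Consider the interval
$$\mathcal J=\big\{t\in[\tfrac12,\tfrac32]:v(tK)\ge R^{-1/6}\big\},$$
which contains $1$. We claim that
\begin{equation}\label{logistic}
tF'(t)=I(tK)\ge c\,F(t)(1-F(t))\log R\qquad\text{for }t\in\mathcal J .
\end{equation}
This is clear if $I(tK)\ge\log R$. Otherwise $\delta(tK)\le(CR^{-1}\log R)^{1/3}\le R^{-1/4}$. Then $v(tK)/\delta(tK)\ge R^{1/12}$, and Theorem \ref{kkl} gives \eqref{logistic}.

Thus $\log\frac F{1-F}$ vanishes at $1$ and has derivative at least $c\log R$ on $\mathcal J$. Let $0<\varepsilon\le\frac12$ and $t=1\pm\varepsilon$. If $t\in\mathcal J$, we get $\min\{F(t),1-F(t)\}\le R^{-c\varepsilon}$. If $t\notin\mathcal J$, this minimum is at most $2R^{-1/6}$. This proves \eqref{median} for $\varepsilon\le\frac12$.

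The case $\varepsilon=\frac12$ and \eqref{lip} give $1-\Phi(3/(2b))\le CR^{-c}$, and hence $b^2\le C/\log R$. Now \eqref{conc} implies \eqref{median} for $\varepsilon>\frac12$.

Integrating \eqref{median} shows that $|\E\|G\|-1|\le C/\log R$. Also, $\E\|G\|\ge\frac12$. So the assertion follows from \eqref{median} when $\varepsilon\log R$ exceeds a large absolute constant. For the remaining $\varepsilon$ it holds after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ellthm}]
Differentiating the density of $e^{tX}G$ gives
$$\frac d{dt}\Big|_{t=0}\E\|e^{tX}G\|^p=\tr(XH).$$
By \eqref{ell}, this vanishes when $\tr X=0$. So $H$ is a multiple of the identity, and $R=n$. The tail bound in (1) is now Theorem \ref{effective}, and the variance bound follows by integration.

Part (2) follows by Milman's net argument \cite{Mil}. Let $\mathbf G$ be an $n\times k$ matrix with independent standard Gaussian entries. Its range is Haar distributed. Put $\varepsilon'=\varepsilon/40$ and take an $\varepsilon'$-net of $S^{k-1}$ with at most $(3/\varepsilon')^k$ points. Let $f$ be either $\|\cdot\|$ or the Euclidean norm, scaled so that $\E f(G)=1$. Both have $R=n$. By Theorem \ref{effective} and the bound on $k$, with probability at least $1-Cn^{-c\varepsilon}$ we have $|f(\mathbf Gx)-1|\le\varepsilon'$ for both norms and all $x$ in the net. On this event,
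$$1-\varepsilon'-\varepsilon'\,\frac{1+\varepsilon'}{1-\varepsilon'}\le f(\mathbf Gx)\le\frac{1+\varepsilon'}{1-\varepsilon'}\qquad\text{for all }x\in S^{k-1}.$$
Taking the quotient of the two norms gives (2).
\end{proof}

\begin{remark}
Suppose that $K\in\Ke$ is invariant under a subgroup of $O(n)$ that acts irreducibly. Then \eqref{isotropic} holds for every dilate of $K$. So $F(t)=\gamma^n(tK)$ satisfies $tF'\ge cF(1-F)\log n$ for all $t>0$. Thus $F$ passes from $\varepsilon$ to $1-\varepsilon$ while $\log t$ increases by at most $C\log(1/\varepsilon)/\log n$. Inequality \eqref{old} gives this only with $\sqrt{\log n}$ in the denominator.
\end{remark}

\section{A junta theorem for convex bodies}\label{secjunta}

Here we apply the entropy estimate to the directions of small influence only. We need the following perimeter bound, whose proof is taken from Nazarov \cite{Naz}.

\begin{lemma}\label{nazarov}
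If $K\in\Ke$ and $I\ge\max\{I(K),1\}$, then $\Per(K)\le2\sqrt I$.
\end{lemma}

\begin{proof}
On regular boundary points $x$ and for $s>0$, the map $(x,s)\mapsto x+s\nu_K(x)$ is injective and does not decrease volume. Since $\int_0^\infty e^{-hs-s^2/2}ds\ge(1+h)^{-1}$ for $h\ge0$, we get
$$\int_{S^{n-1}}\frac{dS_{\gamma^n}(K,\cdot)}{1+h_K}\le\gamma^n(\R^n\setminus K)\le1 .$$
The Cauchy-Schwarz inequality gives $\Per(K)^2\le\Per(K)+I(K)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{junta}]
With a large absolute constant $C_0$ to be chosen, put
$$\tau=\frac{\varepsilon^2}{64I},\qquad\eta=\exp\Big(-\frac{C_0}\tau\log^2\frac1\tau\Big).$$
Let $E$ be spanned by the eigenvectors of $A(K)$ with eigenvalue greater than $\eta$. Then $\dim E\le I/\eta$, which is a bound of the stated form. Let $\Pi$ be the projection onto $E^\perp$. We claim that
\begin{equation}\label{smallq}
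q(1-\tau)\le\tau .
\end{equation}

Suppose not. By \eqref{Wder}, $q(1-\tau/2)\le1/\tau$. Divide $[1-\tau,1-\tau/2]$ into $m=\lceil2\log(1/\tau)\rceil$ intervals of equal length $16d$. One of them, say $[s,s+16d]$, satisfies $q(s+16d)\le e\,q(s)$. Note that $q(s)>\tau$. Lemma \ref{nuclear} gives $D\le9/\tau^2$. So Lemma \ref{entropy} with $\theta=\tau^{-3}$ yields
$$\Ent(\Gamma_s)\le4\Big(\frac{32em}\tau\,q(s)\log\frac e{\tau^3}+9\tau\Big)\le\frac{Cq(s)}\tau\log^2\frac1\tau ,$$
where $C$ does not depend on $C_0$. By Lemma \ref{covariance}, $\|\Gamma_s\|_\infty\le2\eta/\tau$. Hence \eqref{Sbounds} gives $\Ent(\Gamma_s)\ge q(s)\log(\tau^2/(2\eta))$. For large $C_0$ the two bounds contradict each other. This proves \eqref{smallq}.

Let $f$ be obtained from $1_K$ by Gaussian integration over the variables in $E^\perp$. Choose coordinates adapted to $E\oplus E^\perp$, and let $|\alpha|_\perp$ be the degree of $H_\alpha$ in the variables of $E^\perp$. Then $q(t)=\sum_\alpha|\alpha|_\perp t^{|\alpha|-1}a_\alpha^2$. By \eqref{ledoux}, Lemma \ref{nazarov} and \eqref{smallq},
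\begin{align*}
\int f(1-f)\,d\gamma^n&=\int(1_K-f)^2d\gamma^n=\sum_{|\alpha|_\perp\ge1}a_\alpha^2\\
&\le W(1)-W(1-\tau)+q(1-\tau)\le2\sqrt{\tau I}+\tau\le\frac\varepsilon2 .
\end{align*}
The function $f$ is even and log-concave, so $J=\{f\ge\frac12\}$ is symmetric and convex, and $J=J+E^\perp$. Finally,
$$\gamma^n(K\triangle J)=\int\min\{f,1-f\}\,d\gamma^n\le2\int f(1-f)\,d\gamma^n\le\varepsilon .$$
\end{proof}

\end{document}
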